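\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\alph*)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tria}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\skp}[2]{\langle #1,#2\rangle}
\newcommand{\dt}{\,\mathrm{d}t}

\begin{document}

\title[Stability of the $L^2$-projection]{When Is the $L^2$-Projection onto Lagrange Finite Elements Stable?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions $d$ and degrees $k$ for which shape regularity implies maximum norm stability of the $L^2$-projection onto Lagrange finite elements. For $d=2$ and $k\geq 3$ the projection is stable on all triangulations, without any mesh condition. For $d=k=2$, and for $d\geq3$ and every $k$, stability fails on shape-regular triangulations. We also show that $H^1$-stability requires a grading condition in every dimension $d\ge2$, and we find the critical grading, exactly for $k=1$ and up to a factor of two for all $k$. For linear elements in three dimensions the critical grading for the maximum norm is $9^{1/3}>2$. This leads to $L^p$-stability on three-dimensional bisection meshes for all $p$ and all degrees.
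\end{abstract}
\maketitle

\section{Introduction}
The $L^2$-projection onto a finite element space is a contraction in $L^2$, but the analysis of time-dependent problems needs bounds in other norms. Its $H^1$-stability characterizes the quasi-optimal Galerkin discretizations of linear parabolic equations~\cite{TV16}, and nonlinear equations call for bounds in $L^p$ and $W^{1,p}$~\cite{BDSW21}. On quasi-uniform meshes such bounds are classical~\cite{DDW75}. Adaptive meshes are far from quasi-uniform, so one wants to know which mesh conditions are really needed.

In one dimension the projection is bounded in the maximum norm on all partitions~\cite{Cie63,CT87,Sha01}, whereas $H^1$-stability requires control of the mesh grading~\cite{CT87,BY14}. For $d\geq2$ a long line of work provides sufficient conditions~\cite{CT87,BPS02,Car02,BY14,DST21}, and Diening, Storn, and Tscherpel~\cite{DST23}, extending~\cite{GHS16}, proved the grading estimate that makes them applicable to bisection in any dimension. Little is known about necessity. Answering a question of Ciesielski, Oswald~\cite{Osw08} showed that for linear elements there is no maximum norm bound over all triangulations, but his meshes degenerate. To our knowledge no shape-regular counterexample is available for $d\geq2$ in any of these norms. For $H^1$ this gap is pointed out in the recent paper~\cite{DLT26}.

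Let $\Omega\subset\R^d$, $d\geq2$, be a bounded polyhedral Lipschitz domain with a conforming triangulation $\tria$. Let $\Pi$ be the $L^2(\Omega)$-orthogonal projection onto the space $\LL_k(\tria)$ of continuous piecewise polynomials of degree at most $k\geq1$. We call $\Pi$ \emph{$W^{s,p}$-stable} on a family of triangulations, for $s\in\{0,1\}$ and $p\in[1,\infty]$, if
\[
\norm{\nabla^s\Pi f}_{p}\leq C\norm{\nabla^s f}_{p}\qquad\text{for all }f\in W^{s,p}(\Omega)
\]
with one constant $C$ for the whole family. We use the notion of grading of~\cite{DST23}.

\begin{definition}
A family of triangulations has \emph{grading} $\gamma\geq1$ if each member $\tria$ admits a function $h\colon\tria\to(0,\infty)$ such that $h(T)\eqsim\operatorname{diam}(T)$ uniformly in the family, and $h(T)\leq\gamma\,h(T')$ whenever $T\cap T'\neq\emptyset$.
\end{definition}

Every shape-regular family has some finite grading. Our main result settles the maximum norm problem.

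\begin{theorem}[Main result]\label{thm:main}\leavevmode
\begin{enumerate}
\item Let $d=2$ and $k\geq3$. There is a constant $C$ depending only on $k$ such that $\norm{\Pi f}_p\leq C\norm f_p$ for every triangulation, every $p\in[1,\infty]$, and every $f\in L^p(\Omega)$.
\item Let $d=k=2$, or let $d\geq3$ and $k\geq1$. There are a shape-regular sequence of nested triangulations $\tria_n$ of a simplex $\Omega$ and a function $f\in C_c^\infty(\Omega)$ whose projections satisfy $\sup_n\norm{\Pi_nf}_\infty=\infty$.
\end{enumerate}
\end{theorem}

The remaining case $d=2$, $k=1$ is treated in~\cite{Osw08}, see also Remark~\ref{rem:linear}. Thus, for $d\geq2$, the projection is $L^\infty$-stable on the family of all triangulations if and only if $d=2$ and $k\geq3$. It is $L^\infty$-stable on every shape-regular family if and only if $d=2$ and $k\neq2$.

To state the result on Sobolev stability let $m\coloneqq\lfloor\frac{d+1}2\rfloor$, $n\coloneqq\lceil\frac{d+1}2\rceil$, and
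\begin{equation}\label{eq:constants}
\begin{gathered}
\Gamma(c)\coloneqq\frac{1+\sqrt{1-c^2}}{c},\qquad c_{d,k}\coloneqq\Big(\frac{mn}{(k+m)(k+n)}\Big)^{1/2},\\
\gamma_+\coloneqq\Gamma(c_{d,k}),\qquad
\gamma_-\coloneqq\begin{cases}\gamma_+&\text{if }k=1,\\ \Gamma\big(\tfrac{d}{k+d}\big)&\text{if }k\geq2.\end{cases}
\end{gathered}
\end{equation}
From $\frac{d}{2k+d}\leq c_{d,k}\leq\frac d{k+d}$ we obtain $1+\frac{2k}d<\gamma_-\leq\gamma_+<2(1+\frac{2k}d)$.

\begin{theorem}[Critical grading]\label{thm:sobolev}
Let $d\geq2$ and $k\geq1$.
\begin{enumerate}
\item If $\gamma^{s+d|1/2-1/p|}<\gamma_-$, then $\Pi$ is $W^{s,p}$-stable on every shape-regular family with grading $\gamma$.
\item If $\gamma>\gamma_+$, there are a shape-regular sequence of triangulations of a simplex $\Omega$ with grading $\gamma$ and a function $f\in C_c^\infty(\Omega)$ with $\sup_n\norm{\nabla\Pi_nf}_1=\infty$. In particular, $W^{1,p}$-stability fails for every $p$.
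\end{enumerate}
\end{theorem}

For linear elements part (a) is essentially known~\cite{CT87,BPS02,Car02,DST21}, and part (b) shows that for $H^1$ it cannot be improved. The critical grading is $\sqrt2+\sqrt3$ for $d=2$ and $(3+\sqrt5)/2$ for $d=3$. It is smaller than two for $d\geq8$.

For linear elements on tetrahedra we also find the thresholds in $L^p$. Set
\begin{equation}\label{eq:theta}
\theta(\lambda)\coloneqq\frac{3-2\lambda}{3\lambda(4-\lambda)},\qquad p^*\coloneqq\min_{1<\lambda<3/2}\frac{-\log\theta(\lambda)}{\log\lambda}\approx11.83 .
\end{equation}

\begin{theorem}[Linear elements in three dimensions]\label{thm:3d}
Let $d=3$ and $k=1$.
\begin{enumerate}
\item If $2\leq p<p^*$, then $\Pi$ is $L^p$-stable on the family of all triangulations. If $p>p^*$, then $L^p$-stability fails on some shape-regular family.
\item If $\gamma<9^{1/3}$, then $\Pi$ is $L^\infty$-stable on every shape-regular family with grading $\gamma$. If $\gamma>9^{1/3}$, then $L^\infty$-stability fails on some such family.
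\end{enumerate}
\end{theorem}

Exponents $p<2$ follow by duality. By~\cite[Thm.~1.2]{DST23}, the triangulations obtained by Maubach--Traxler bisection from an initial triangulation that is colored or satisfies the matching neighbor condition form a shape-regular family with grading two. This is just below $9^{1/3}\approx2.08$.

\begin{corollary}[Bisection]\label{cor:bisection}
On these bisection meshes the following holds for all $p\in[1,\infty]$.
\begin{enumerate}
\item For $d\leq3$ the projection is $L^p$-stable for all $k\geq1$.
\item It is $W^{1,p}$-stable for $d=2$ and $k\geq2$, for $d=3$ and $k\geq6$, and for any $d$ and $k\geq d\,2^{d/2}$.
\end{enumerate}
\end{corollary}

The best previous criterion for general degree~\cite{DST21} has the form of Theorem~\ref{thm:sobolev}(a) with $(\sqrt{2k+d}+\sqrt k)/(\sqrt{2k+d}-\sqrt k)$ in place of $\gamma_-$. (The factor $d$ in the exponent is missing where this criterion is quoted in~\cite[Thm.~1.3]{DST23}.) That bound is better than ours for $2\le k<d$, but it never exceeds $3+2\sqrt2$. For bisection it gives $L^\infty$-stability in three dimensions only for $k\geq2$. It gives $W^{1,\infty}$-stability for $k\geq3$ if $d=2$, for $k\geq70$ if $d=3$, and for no degree if $d\geq4$. In contrast, $\gamma_-\to\infty$ as $k\to\infty$. Hence on any given shape-regular family all stability estimates hold once the degree is large enough.

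The proofs rest on the following tools and are assembled in Section~\ref{sec:summary}.
\begin{itemize}
\item In the plane we compute the \emph{angles} between vertex and edge functions. For $k\geq3$ they make the mass matrix block diagonally dominant, whatever the areas of the triangles are (Section~\ref{sec:planar}).
\item A \emph{sign-changing operator} bounds the interaction across one layer of simplices by $d/(k+d)$. For linear tetrahedral elements we use \emph{nonlinear test functions} (Section~\ref{sec:graded}).
\item A \emph{substitution principle} turns one finite set of simplices into a shape-regular sequence of triangulations with controlled grading (Section~\ref{sec:substitution}).
\item This reduces all counterexamples to finite constructions with a large \emph{gain} between two vertices (Section~\ref{sec:gain}).
\end{itemize}
Our counterexamples have large shape regularity constants and are not generated by bisection. We do not decide whether the degree restrictions in Corollary~\ref{cor:bisection}(b) can be removed, nor what happens exactly at the critical values.

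\section{Complexes and cones}\label{sec:prelim}
This section fixes the notation and describes finite element spaces on cones.

\subsection{Notation}
A \emph{complex} $\K$ is a finite set of $d$-simplices in $\R^d$, any two of which are disjoint or meet in a common subsimplex. Its union $\bigcup\K$ need not be the closure of a domain. We define $\LL_k(\K)$ and $\Pi$ as before and let $\LL_0(\K)$ be the space of constants. The hat function of a vertex $v$ is $\varphi_v$, its support is $\omega_v$, and $(\cdot,\cdot)$ is the $L^2$ inner product.

Let $G_k=G_k^\K$ be the reproducing kernel of $\LL_k(\K)$, so that $(u,G_k(a,\cdot))=u(a)$. Since $G_k(a,a)=\max_u u(a)^2/\norm u_2^2$, every vertex $a$ satisfies
\begin{equation}\label{eq:diag}
|\omega_a|^{-1}\leq G_k(a,a)\leq C(d,k)\,|\omega_a|^{-1}\qquad\text{for }k\geq1 .
\end{equation}
The function $w\in\LL_k(\K)$ of least $L^2$-norm with $w(a)=1$ is $G_k(a,\cdot)/G_k(a,a)$. We call its value at a vertex $b$ the \emph{gain} from $a$ to $b$. The gain is invariant under affine maps.

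Split the vertices of a simplex $T$ into those of two subsimplices $F$ and $F'$ with $m$ and $n$ vertices, where $m+n=d+1$. We then write $T=F*F'$ and use the coordinates $(1-t)y+tz$ with $y\in F$, $z\in F'$, and $t\in[0,1]$. The Lebesgue measure is a multiple of
\begin{equation}\label{eq:join}
(1-t)^{m-1}t^{n-1}\dt\,\mathrm dy\,\mathrm dz .
\end{equation}
Averaging over $y$, or over $z$, maps $\PP_k(T)$ into itself, as one sees on barycentric monomials, and is an orthogonal projection. Finally, recall that the orthogonal polynomial $r$ of degree $j$ for the weight $(1-t)^\alpha t^\beta$ on $[0,1]$ satisfies
\begin{equation}\label{eq:jacobi}
\frac{r(1)}{r(0)}=(-1)^j\binom{j+\alpha}{j}\Big/\binom{j+\beta}{j}.
\end{equation}

\subsection{Cones}
The next decomposition is a variant of the classical one in collapsed coordinates~\cite{Dub91}. Its radial factors are alternative orthogonal polynomials in the sense of~\cite{Che06}.

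\begin{lemma}[Cones]\label{lem:cone}
Let $\K$ be a complex in $\R^{d-1}\times\{0\}$ and let $v*\K$ be the cone with apex $v\in\R^{d-1}\times\{1\}$. For $k\geq0$ there are numbers $c_0,\dots,c_k>0$, depending only on $d$ and $k$, such that
\[
G_k^{v*\K}(a,b)=\sum_{j=0}^kc_j\,G_j^\K(a,b)\qquad\text{for all }a,b\in\textstyle\bigcup\K .
\]
The gain between two vertices of a single $d$-simplex is $(-1)^k/\binom{k+d}{k}$.
\end{lemma}
\begin{proof}
In the coordinates $(1-t)v+ty$ the measure is $t^{d-1}\dt\,\mathrm dy$. Expanding in barycentric monomials gives $\LL_k(v*\K)=\sum_{j=0}^kt^j\PP_{k-j}\otimes\LL_j(\K)$. Let $q_j\in t^j\PP_{k-j}$ be a unit vector orthogonal to $t^{j+1}\PP_{k-j-1}$ with respect to $t^{d-1}\dt$. Then $q_j,\dots,q_k$ is an orthonormal basis of $t^j\PP_{k-j}$. As the spaces $\LL_j(\K)$ increase with $j$, we obtain the orthogonal sum
\[
\LL_k(v*\K)=\bigoplus_{j=0}^kq_j\otimes\LL_j(\K).
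\]
This proves the formula with $c_j=q_j(1)^2$. These numbers are positive by~\eqref{eq:jacobi}, because $q_j/t^j$ is an orthogonal polynomial for the weight $t^{2j+d}$. Since $q_j(0)=0$ for $j\geq1$, the function $G_k(v,\cdot)$ is a multiple of $q_0$, and~\eqref{eq:jacobi} gives the gain $q_0(1)/q_0(0)$.
\end{proof}

\section{Stability on arbitrary planar triangulations}\label{sec:planar}
In one dimension, eliminating the interior unknowns leaves a diagonally dominant system, cf.~\cite{CT87}. We show that a block version of this fact holds for $d=2$ and $k\geq3$. Sections~\ref{sec:vertex} and~\ref{sec:edge} treat a single triangle, and Section~\ref{sec:dominance} contains the global argument. Throughout this section
\[
\nu\coloneqq\tbinom{k+2}{2},\qquad\skp uv\coloneqq\frac1{|T|}\int_Tuv,\qquad\norm u\coloneqq\skp uu^{1/2},
\]
and $m_F(u)$ denotes the mean of $u$ over an edge $F$.

\subsection{Vertex functions}\label{sec:vertex}
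Let $L$ be the Legendre polynomial of degree $k+1$ on $[0,1]$ with $L(0)=1$. Then $L(1)=-(-1)^k$, $L'(0)=-2\nu$, and $L''(0)=2\nu(\nu-1)$. We set
\[
\psi(t)\coloneqq(1-t)L''(t)/L''(0),\qquad\psi_v\coloneqq\psi(1-\varphi_v).
\]
The function $\psi_v$ has degree $k$, equals one at $v$, and is supported in $\omega_v$. Its mean over any edge containing $v$ is
\begin{equation}\label{eq:beta}
\beta\coloneqq\int_0^1\psi\dt=\frac{L(1)-L(0)-L'(0)}{L''(0)}\in\Big(0,\frac1{\nu-1}\Big].
\end{equation}

\begin{lemma}[Vertex functions]\label{lem:vertex}
Let $F$ be the edge of $T$ opposite to $v$. All $u\in\PP_k(T)$ satisfy
\[
\skp u{\psi_v}=\frac{u(v)-(-1)^km_F(u)}{\nu(\nu-1)}\qquad\text{and}\qquad|m_F(u)|\leq\sqrt\nu\,\norm u .
\]
\end{lemma}
\begin{proof}
Let $\bar u(t)$ be the mean of $u$ over $\{1-\varphi_v=t\}$. Then $\bar u\in\PP_k$, $\bar u(0)=u(v)$, $\bar u(1)=m_F(u)$, and $\skp u{\psi_v}=2\int_0^1\bar u\psi\,t\dt$. Two integrations by parts and $L\perp\PP_k$ give
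\[
\int_0^1\bar u\,t(1-t)L''\dt=\bar u(0)L(0)+\bar u(1)L(1),
\]
which proves the identity. The orthonormal polynomial of degree $j$ for the measure $2t\dt$ has the value $\sqrt{j+1}$ at $t=1$. Hence $\bar u(1)^2\leq\sum_{j=0}^k(j+1)\norm{\bar u}^2\leq\nu\norm u^2$.
\end{proof}

\subsection{Edge functions}\label{sec:edge}
Let $B_T\subset\PP_k(T)$ be the space of polynomials vanishing on $\partial T$. For an edge $F$ of $T$ let $Y_F$ consist of all $y\in\PP_k(T)$ that vanish on the other two edges and are orthogonal to $B_T$. Every polynomial in $\PP_k(F)$ that vanishes at the end points is the trace of exactly one $y\in Y_F$. By affine invariance $\norm y$ depends only on this trace and not on $T$. Exchanging the end points of $F$ is an isometry of $Y_F$. It splits each element orthogonally into an even and an odd part.

\begin{lemma}[Edge functions]\label{lem:edge}
Let $k\geq2$ and let $F,F',F''$ be the edges of $T$. Let $x\in Y_F$ have norm one and let $\alpha$ be the norm of its even part. Then all $y'\in Y_{F'}$ and $y''\in Y_{F''}$ of norm at most one satisfy
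\[
\skp x{y'+y''}^2\leq\frac{13+5\varrho\,(2\alpha^2-1)}{18}\qquad\text{with }\varrho\coloneqq(-1)^k\frac6\nu .
\]
\end{lemma}
\begin{proof}
\textit{Step 1 (Two edges).} Let $v=F\cap F'$. We use the coordinate $t=1-\varphi_v$ and a parameter $\xi\in[-1,1]$ on $F''$, such that $F=\{\xi=1\}$ and $F'=\{\xi=-1\}$. As in Lemma~\ref{lem:cone}, the polynomials vanishing on $F''$ form the orthogonal sum $\bigoplus_{j=0}^{k-1}\chi_j\otimes\PP_j$, where $0\neq\chi_j\in(1-t)t^j\PP_{k-1-j}$ is orthogonal to $(1-t)t^{j+1}\PP_{k-2-j}$ with respect to $t\dt$. Such a polynomial vanishes on $F$, or on $F'$, if and only if each of its components does.

Let $R_j$ be the derivative of the Legendre polynomial of degree $j+1$ on $[-1,1]$, scaled to $R_j(1)=1$. It has the parity of $j$, and $\int_{-1}^1R_j^2=4/((j+1)(j+2))$. For $j\geq1$ the orthogonal complement of $(1-\xi^2)\PP_{j-2}$ in $\PP_j$ is spanned by $R_j$ and $R_{j-1}$. Therefore
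\[
\chi_j\otimes(R_j+R_{j-1})\qquad\text{and}\qquad\chi_j\otimes(R_j-R_{j-1}),\qquad j=1,\dots,k-1,
\]
are orthogonal bases of $Y_F$ and $Y_{F'}$, respectively. Members with different indices are orthogonal. The cosine between the two members with index $j$ is
\[
\frac{\int R_j^2-\int R_{j-1}^2}{\int R_j^2+\int R_{j-1}^2}=-\frac1{j+1}.
\]
Let $e_v\in Y_F$ be the normalized member with index one. Since $\frac14-\frac19=\frac5{36}$, we obtain
\begin{equation}\label{eq:twoedges}
\skp x{y'}^2\leq\tfrac19+\tfrac5{36}\skp x{e_v}^2 .
\end{equation}
The same holds for $y''$ with the mirror image $e_w$ of $e_v$, where $w=F\cap F''$.

\textit{Step 2 (The angle between $e_v$ and $e_w$).} Let $\partial$ be the derivative at $v$ along $F$. It vanishes on the members with index $j\geq2$. Thus $\skp y{e_v}=\partial y/\partial e_v$ for all $y\in Y_F$. The trace of $e_v$ is $t(1-t)r(t)$, where $r$ is an orthogonal polynomial of degree $k-2$ for the weight $(1-t)^2t^4$. By~\eqref{eq:jacobi},
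\[
\skp{e_w}{e_v}=\frac{r(1)}{r(0)}=(-1)^k\binom k2\Big/\binom{k+2}4=\varrho .
\]
Since $e_v+e_w$ is even and $e_v-e_w$ is odd, it follows that
\begin{align*}
\skp x{e_v}^2+\skp x{e_w}^2&=\tfrac12\skp x{e_v+e_w}^2+\tfrac12\skp x{e_v-e_w}^2\\
&\leq(1+\varrho)\alpha^2+(1-\varrho)(1-\alpha^2).
\end{align*}
We insert this and~\eqref{eq:twoedges} into $\skp x{y'+y''}^2\leq2\skp x{y'}^2+2\skp x{y''}^2$.
\end{proof}

\subsection{Diagonal dominance}\label{sec:dominance}
\begin{proposition}[Planar complexes]\label{pro:planar}
For $d=2$ and $k\geq3$ we have $\norm{\Pi f}_\infty\leq C(k)\norm f_\infty$ on every complex.
\end{proposition}
\begin{proof}
Let $\norm f_\infty=1$. We decompose
\[
u\coloneqq\Pi f=\sum_vu(v)\psi_v+\sum_Fy_F+\sum_Tb_T,
\]
where $b_T\in B_T$, and where $y_F$ is continuous, belongs to $Y_F$ on each triangle containing $F$, and vanishes elsewhere. Set $X\coloneqq\max_v|u(v)|$ and $Y\coloneqq\max_F\norm{y_F}$. The first two sums are orthogonal to $B_T$, so $\norm{b_T}\leq1$. It remains to bound $X$ and $Y$.

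We test with $\psi_v$ at a vertex with $|u(v)|=X$. By Lemma~\ref{lem:vertex}, the area-weighted mean over all triangles $[v,w,w']$ of
\[
u(v)-(-1)^k\big(\beta u(w)+\beta u(w')+m_{[w,w']}(y_{[w,w']})\big)
\]
is bounded by $C(k)$. With~\eqref{eq:beta} this gives
\begin{equation}\label{eq:X}
\frac{\nu-3}{\nu-1}\,X\leq\sqrt\nu\,Y+C(k).
\end{equation}
If $Y>0$, we test with $x\coloneqq y_F/Y$ for an edge with $\norm{y_F}=Y$. On a triangle with edges $F,F',F''$ and vertex $v$ opposite to $F$, Lemma~\ref{lem:vertex} gives
\[
\skp ux=Y+\skp x{y_{F'}+y_{F''}}-(-1)^k\frac{u(v)\,m_F(x)}{\nu(\nu-1)} .
\]
The area-weighted mean of the left-hand side equals that of $\skp fx\leq1$. The odd part of $x$ has mean zero on $F$, so $|m_F(x)|\leq\alpha\sqrt\nu$. Lemma~\ref{lem:edge} and~\eqref{eq:X} now yield
\[
Y\leq\eta\,Y+C(k)\qquad\text{with }\eta\coloneqq\Big(\frac{13+5\varrho\,(2\alpha^2-1)}{18}\Big)^{1/2}+\frac\alpha{\nu-3}.
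\]

\textit{Case 1 ($k\geq4$).} Here $\nu\geq15$ and $|\varrho|\leq\frac25$. Thus $\eta\leq\sqrt{5/6}+\frac1{12}<1$.

\textit{Case 2 ($k=3$).} Here $\nu=10$ and $\varrho=-\frac35$. The Cauchy--Schwarz inequality gives
\[
\eta=\tfrac13\sqrt{8-3\alpha^2}+\tfrac17\alpha\leq\sqrt{8\big(\tfrac19+\tfrac1{147}\big)}=\sqrt{\tfrac{416}{441}}<1 .
\]
In both cases $Y\leq C(k)$, and~\eqref{eq:X} bounds $X$.
\end{proof}

\begin{remark}[Linear elements]\label{rem:linear}
Let $k=1$, $\norm f_\infty=1$, and $u=\Pi f$. Testing with $\varphi_v$ gives
\begin{equation}\label{eq:linear}
\sum_{T=[v,w,w']}|T|\big(2u(v)+u(w)+u(w')\big)=12(f,\varphi_v).
\end{equation}
This implies the stability on shape-regular families stated in~\cite{Osw08}. Indeed, suppose that $u(v)=X\coloneqq\norm u_\infty$. The areas in~\eqref{eq:linear} are comparable and $X+u\geq0$, so $u=-X+O(1)$ at all neighbors of $v$. By the same argument $u=X+O(1)$ at all neighbors of such a neighbor $w$. A common neighbor of $v$ and $w$ shows that $X=O(1)$.
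\end{remark}

\section{Stability on graded triangulations}\label{sec:graded}
We prove a decay estimate in Section~\ref{sec:decay} and convert it into stability in Section~\ref{sec:stability}. Section~\ref{sec:nonlinear} treats linear elements on tetrahedra. Let $\delta(T,T')$ be the least number of steps from $T$ to $T'$ through intersecting simplices. In a shape-regular family with grading $\gamma$, the simplices with $\delta(T,T')\leq j$ lie in a ball of radius $C(j+1)\gamma^jh(T')$. Consequently,
\begin{equation}\label{eq:volume}
\sum_{T\in\tria}W^{-\delta(T,T')}|T|\lesssim|T'|\qquad\text{for any fixed }W>\gamma^d .
\end{equation}

\subsection{Decay estimate}\label{sec:decay}
The nonzero monomials $\varphi^\alpha=\prod_v\varphi_v^{\alpha_v}$ with $|\alpha|=k$ form a basis of $\LL_k(\tria)$. Given a set $A$ of vertices, we define a linear operator $J$ on $\LL_k(\tria)$ by
\[
J\varphi^\alpha\coloneqq\Big(\frac2k\sum_{v\in A}\alpha_v-1\Big)\varphi^\alpha .
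\]
It is a signed sum of the decomposition operators of~\cite{DST21}. We have $Ju=u$ on subsimplices with all vertices in $A$, and $Ju=-u$ on subsimplices with no vertex in $A$.

\begin{lemma}[Sign-changing operator]\label{lem:J}
For all $u\in\LL_k(\tria)$ and $T\in\tria$ we have $\norm{Ju}_{L^2(T)}^2\leq\kappa\norm u^2_{L^2(T)}$ with $\kappa=1+2d/k$. For $d=k=2$ one can take $\kappa=5/2$.
\end{lemma}
\begin{proof}
We may assume that $T=F*F'$, where $F'$ has $n\geq1$ vertices in $A$ and $F$ has $m\geq1$ vertices outside of $A$. We fix $y$ and $z$ in~\eqref{eq:join} and regard $u$ as a polynomial in $t$. Then $Ju=(2t-1)u+\frac2kt(1-t)u'$. With $\mu\coloneqq(1-t)^{m-1}t^{n-1}$ and $\tilde\mu\coloneqq t(1-t)\mu$ we get
\[
\frac{k^2}4\int_0^1\big(u^2-(Ju)^2\big)\mu\dt=\int_0^1\big(k^2u^2+k(1-2t)uu'-t(1-t)(u')^2\big)\tilde\mu\dt .
\]
The Jacobi operator for the weight $\tilde\mu$ has the eigenvalues $j(j+m+n+1)$. This fact and an integration by parts give
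\begin{align*}
\int_0^1t(1-t)(u')^2\tilde\mu\dt&\leq k(k+m+n+1)\int_0^1u^2\tilde\mu\dt,\\
\int_0^1(1-2t)uu'\tilde\mu\dt&=\int_0^1\Big(t(1-t)-\tfrac12(1-2t)\big(n(1-t)-mt\big)\Big)u^2\mu\dt .
\end{align*}
Collecting terms we find
\[
\frac{k^2}4\int_0^1\big(u^2-(Ju)^2\big)\mu\dt\geq-\frac k2\int_0^1\big(n(1-t)+mt\big)u^2\mu\dt .
\]
The first claim follows since $m,n\leq d$.

For $d=k=2$ we may assume by symmetry that $\mu=t$. In the basis $(1-t)^2$, $t(1-t)$, $t^2$ we have $J=\operatorname{diag}(-1,0,1)$, and the Gram matrix is a multiple of $H$, where
\[
H=\begin{pmatrix}2&1&1\\1&1&2\\1&2&10\end{pmatrix},\qquad5H-2JHJ=\begin{pmatrix}6&5&7\\5&5&10\\7&10&30\end{pmatrix}.
\]
The last matrix is positive definite, as its leading minors are $6,5,5$.
\end{proof}

\begin{proposition}[Decay]\label{pro:decay}
Let $c\coloneqq(\kappa-1)/(\kappa+1)$ for $k\geq2$, let $c\coloneqq c_{d,1}$ for $k=1$, and let $1<\rho<\Gamma(c)$. If $f$ is supported in the union of $\mathcal U\subset\tria$, then
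\[
\sum_{T\in\tria}\rho^{2\delta(T,\mathcal U)}\norm{\Pi f}^2_{L^2(T)}\leq C(c,\rho)\,\norm f_2^2 .
\]
\end{proposition}
\begin{proof}
\textit{Step 1 (Layers).} Let $\ell(v)$ be the edge distance from a vertex $v$ to the vertices of $\mathcal U$. Let $\Sigma_j$ be the union of all subsimplices whose vertices all have $\ell=j$. Let $\Lambda_j$ be the union of all $T\in\tria$ having vertices with $\ell=j-1$ and with $\ell=j$. The space $Z\subset\LL_k(\tria)$ of functions vanishing on all $\Sigma_j$ is a direct sum of spaces supported in single layers $\Lambda_j$. Since $f$ is supported in $\Sigma_0$, the function $u\coloneqq\Pi f$ is orthogonal to $Z$.

Let $u_j\in\LL_k(\tria)$ be the function orthogonal to $Z$ that equals $u$ on $\Sigma_j$ and vanishes on all other $\Sigma_i$. Then $u_j$ is supported in $\Lambda_j\cup\Sigma_j\cup\Lambda_{j+1}$ and $u=\sum_ju_j$.

\textit{Step 2 (Angles).} We claim that
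\begin{equation}\label{eq:angle}
|(u_{j-1},u_j)|\leq c\,\norm{u_{j-1}}_{L^2(\Lambda_j)}\norm{u_j}_{L^2(\Lambda_j)} .
\end{equation}
Take $A=\{\ell\geq j\}$. For $a,b\in\R$ the functions $J(au_j+bu_{j-1})$ and $au_j-bu_{j-1}$ differ by an element of $Z$. Orthogonality and Lemma~\ref{lem:J} imply
\[
\norm{au_j-bu_{j-1}}^2_{L^2(\Lambda_j)}\leq\kappa\,\norm{au_j+bu_{j-1}}_{L^2(\Lambda_j)}^2 .
\]
Choosing $a$ and $b$ such that both summands have norm one gives~\eqref{eq:angle} for $k\geq2$.

For $k=1$ the inner product on a simplex is, in terms of vertex values,
\begin{equation}\label{eq:mass}
\int_Txy=\frac{|T|}{(d+1)(d+2)}\Big(\sum_ix_iy_i+\sum_ix_i\sum_iy_i\Big).
\end{equation}
If $x$ and $y$ are carried by complementary sets of $m$ and $n$ vertices, then $\sum x_i^2\geq(\sum x_i)^2/m$ and $\sum y_i^2\geq(\sum y_i)^2/n$. Their squared cosine is thus at most $mn/((m+1)(n+1))\leq c_{d,1}^2$. Summing over the layer gives~\eqref{eq:angle}.

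\textit{Step 3 (Summation).} For $j\geq1$ we have $(u,u_j)=(f,u_j)=0$, that is, $\norm{u_j}_2^2=-(u_{j-1},u_j)-(u_j,u_{j+1})$. By~\eqref{eq:angle} and Young's inequality,
\[
\sum_{j\geq1}\rho^{2j}\norm{u_j}_2^2\leq\sum_{j\geq1}(\rho^{2j}+\rho^{2j-2})|(u_{j-1},u_j)|\leq\frac{c\,(\rho+\rho^{-1})}2\sum_{j\geq0}\rho^{2j}\norm{u_j}_2^2 .
\]
The last prefactor is less than one because $\rho<\Gamma(c)$. So the sum is bounded by a multiple of $\norm{u_0}_2^2$, and~\eqref{eq:angle} shows that $(1-c)\norm{u_0}_2^2\leq\norm u_2^2\leq\norm f_2^2$. The claim follows since $\delta(T,\mathcal U)\leq j+1$ whenever $u_j|_T\neq0$.
\end{proof}

\subsection{From decay to stability}\label{sec:stability}
The next step is the maximal function argument of~\cite[Sec.~4]{DST21}, which we include for completeness.

\begin{proposition}[Stability under grading]\label{pro:stability}
Let $c$ be as in Proposition~\ref{pro:decay}. If $\gamma^{s+d|1/2-1/p|}<\Gamma(c)$, then $\Pi$ is $W^{s,p}$-stable on every shape-regular family with grading $\gamma$.
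\end{proposition}
\begin{proof}
Let $w$ be a positive piecewise constant weight whose values on intersecting simplices differ by a factor of at most $\rho_0\in(1,\Gamma(c))$. The sets $\{\rho_0^i\leq w<\rho_0^{i+1}\}$ with indices $i$ and $j$ have distance at least $|i-j|$. Proposition~\ref{pro:decay} with some $\rho>\rho_0$ and Young's convolution inequality give
\begin{equation}\label{eq:weighted}
\norm{w\Pi f}_2\lesssim\norm{wf}_2 .
\end{equation}
Now let $p>2$, $1/r\coloneqq1-2/p$, and $w\coloneqq h^{\pm s}$. Choose $\rho_1>\gamma^{d(1/2-1/p)}$ with $\rho_1\gamma^s<\Gamma(c)$. By equivalence of norms on $\PP_k$ and duality there is a piecewise constant $g\geq0$ with $\norm g_r=1$ and $\norm{w\Pi f}_p^2\lesssim\int gw^2|\Pi f|^2$. Set $g^*(T)\coloneqq\max_{T'}\rho_1^{-2\delta(T,T')}g(T')\geq g(T)$. Since $\rho_1^{2r}>\gamma^d$, estimate~\eqref{eq:volume} shows that $\norm{g^*}_r\lesssim1$. We apply~\eqref{eq:weighted} with the weight $w\sqrt{g^*}$ and obtain
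\[
\norm{w\Pi f}_p^2\lesssim\int g^*w^2f^2\lesssim\norm{wf}_p^2 .
\]
By self-adjointness the same bound holds for $p<2$. This settles $s=0$. For $s=1$ let $I$ be the Scott--Zhang operator~\cite{SZ90}. An inverse estimate gives
\[
\norm{\nabla\Pi f}_p\lesssim\norm{\nabla If}_p+\norm{h^{-1}\Pi(f-If)}_p\lesssim\norm{\nabla If}_p+\norm{h^{-1}(f-If)}_p\lesssim\norm{\nabla f}_p .\qedhere
\]
\end{proof}

\subsection{Linear elements in three dimensions}\label{sec:nonlinear}
Bramble, Pasciak, and Steinbach~\cite{BPS02} test with weighted vertex values. We use weighted powers of these values instead.

\begin{lemma}[Local inequality]\label{lem:local}
Let either $2\leq p<p^*$ and $W=1$, or $p=8/3$ and $1\leq W<9$. There is a constant $c>0$ such that
\[
\sum_{i=1}^4w_i|u_i|^{p-2}u_i(u_i+S)\geq c\sum_{i=1}^4|u_i|^p\qquad\text{with }S\coloneqq\sum_{i=1}^4u_i
\]
for all $u\in\R^4$ and $w\in[1,W]^4$.
\end{lemma}
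\begin{proof}
By compactness and homogeneity it suffices to show that the left-hand side is positive for $u\neq0$. This is clear for $S=0$, so we scale to $S=1$. The term $|u_i|^{p-2}u_i(u_i+1)$ is negative only if $u_i=-x_i$ with $x_i\in(0,1)$. Let $X$ be the sum of these $x_i$, let $M\coloneqq\sum x_i^{p-1}(1-x_i)$, and let $P>0$ be the sum of the terms with $u_i>0$. We have to show that $WM<P$, which is clear if no term is negative. Note that the positive $u_i$ add up to at least $1+X$, and that $y\mapsto y^{p-1}(1+y)$ is convex and increasing on $[0,\infty)$.

\textit{Case 1 (One negative term).} Jensen's inequality gives $P\geq3y^{p-1}(1+y)$ with $y\coloneqq(1+X)/3$. For $\lambda\coloneqq X/y\in(0,3/2)$ we have $y=1/(3-\lambda)$, and therefore $M/P\leq\lambda^p\theta(\lambda)$. If $2\leq p<p^*$, this is less than one: for $\lambda>1$ by~\eqref{eq:theta}, and for $\lambda\leq1$ because $\lambda\theta(\lambda)\leq\frac14$. If $p=8/3$, the logarithmic derivative of $\lambda^p\theta(\lambda)$ is
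\[
\frac{10(1-\lambda)(6-\lambda)}{3\lambda(3-2\lambda)(4-\lambda)} ,
\]
so $M/P\leq\theta(1)=\frac19$.

\textit{Case 2 (Two or three negative terms).} Now $P\geq2y^{p-1}(1+y)$ with $y\coloneqq(1+X)/2$. Since $y>\frac12$ and $y\geq\max x_i$, we have $P>3y^{p-1}\geq M$. For $p=8/3$ the inequality of arithmetic and geometric means gives $P\geq2y^{5/3}+y^{8/3}\geq3y^2\geq3X$. On the other hand $x^2(1-x)^3\leq\frac{108}{3125}<\frac1{27}$ on $[0,1]$, so $M\leq X/3\leq P/9$.
\end{proof}

\begin{proposition}[Tetrahedral meshes]\label{pro:3d}
The stability statements of Theorem~\ref{thm:3d} hold.
\end{proposition}
\begin{proof}
Let $p$ and $W$ be as in Lemma~\ref{lem:local} and fix $T_0\in\tria$. Let $\ell(v)$ be the edge distance from $v$ to $T_0$. We test $u\coloneqq\Pi f$ with $\sum_vW^{-\ell(v)}|u(v)|^{p-2}u(v)\varphi_v$. Formula~\eqref{eq:mass}, Lemma~\ref{lem:local}, and H\"older's inequality give
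\[
\sum_{T}W^{-\delta(T,T_0)}|T|\,\norm u_{L^\infty(T)}^p\leq C(p,W)\sum_{T}W^{-\delta(T,T_0)}\norm f_{L^p(T)}^p .
\]
For $W=1$ this is $L^p$-stability. If $\gamma^3<9$, we take $p=8/3$ and $W\in(\gamma^3,9)$. By~\eqref{eq:volume} the right-hand side is at most $C|T_0|\norm f_\infty^p$, so $\norm u_{L^\infty(T_0)}\lesssim\norm f_\infty$.
\end{proof}

\section{Self-similar triangulations}\label{sec:substitution}
In this section we show that the gain of a single complex can be iterated within a shape-regular sequence of triangulations. The idea is to surround the complex by simplices of negligible volume.

\subsection{Extension of complexes}
We use the following extension theorem. \emph{If $\Sigma$ is a finite geometric simplicial complex in a $d$-simplex $Q$ and contains the facets of $Q$, then $\Sigma$ is a subcomplex of a triangulation of $Q$.} It goes back to Bing~\cite[Sec.~I.2]{Bin83}, see~\cite{AB14} for general $d$.

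It also follows from the theorem that every finite real fan is a subfan of a complete one~\cite{EI06}. Applied to the cones over $\Sigma\times\{1\}$, this yields a polytopal subdivision of $Q$ containing $\Sigma$. We triangulate it by \emph{starring}: in order of increasing dimension, each cell not in $\Sigma$ is replaced by the cone from an interior point over its boundary. After starring, every simplex with all vertices in $\Sigma$ belongs to $\Sigma$.

\subsection{Substitution}
\begin{proposition}[Substitution principle]\label{pro:subst}
Let $Q$ be a $d$-simplex with vertex $0$ and interior $\Omega$. Let $\K$ be a complex with distinguished vertices $0,b_1,\dots,b_r$, and let $\sigma\in(0,1)$, $\tau>0$, and $N\geq1$ satisfy the following conditions.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item The simplices $Q_i\coloneqq b_i+\sigma Q$ are pairwise disjoint, and $Q_i$ meets $\bigcup\K$ only in $b_i$. The sets $Q_i$ and $\bigcup\K\setminus\{0\}$ lie in $\Omega$.
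\item Every edge path in $\K$ from $0$ to some $b_i$ has at least $N$ edges.
\item For each $z\in[0,2|Q_1|]$, the minimizer $w\in\LL_k(\K)$ of $\norm w_2^2+z\sum_iw(b_i)^2$ subject to $w(0)=1$ satisfies $|w(b_i)|\geq2\tau$ for all $i$.
\end{enumerate}
Then there is a shape-regular sequence of nested triangulations $\tria_n$ of $\Omega$ with grading $\sigma^{-1/N}$ and the following properties.
\begin{enumerate}
\item If $\tau(r\sigma^d)^{1/p}>1$, then $\sup_n\norm{\Pi_nf}_p=\infty$ for some $f\in C_c^\infty(\Omega)$.
\item If $\tau r\sigma^{d-1}>1$, then $\sup_n\norm{\nabla\Pi_nf}_1=\infty$ for some $f\in C_c^\infty(\Omega)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1 (The pattern).} On each facet of $Q_i$ we place a \emph{cap}, namely a $d$-simplex whose apex lies outside of $Q_i$ near the barycenter of the facet. We use translates of the same caps for all $i$, and write $\widehat Q_i$ for the union of $Q_i$ and its caps. For sufficiently flat caps the sets $\widehat Q_i$ still satisfy (S1), and $|\widehat Q_i|\leq2|Q_i|$. Let $\Sigma$ consist of $\K$, the $Q_i$, the caps, the facets of $Q$, and all their subsimplices. We extend $\Sigma$ to a triangulation of $Q$.

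Define a continuous piecewise affine function $\ell$ by its vertex values. On $\K$ it is the minimum of $N$ and the edge distance to $0$, on the $\widehat Q_i$ it equals $N$, and at all other vertices it is zero. We cut the triangulation along the integer level sets of $\ell$ and star. This leaves $\Sigma$ unchanged. Let $\mu$ be the piecewise affine function that is zero at the vertices of $\Sigma$ and one at all others. It vanishes exactly on $\bigcup\Sigma$. We cut along a level set of $\mu$ close to zero and star again. For any given $\varepsilon>0$ this yields a triangulation $\mathcal P$ of $Q$ containing $\Sigma$ such that
\begin{itemize}
\item the oscillation of $\ell$ on each simplex is at most one, and
\item the simplices outside of $\Sigma$ that meet $\bigcup\Sigma$ have total volume at most $\varepsilon$.
\end{itemize}
We fix $\varepsilon$ in Step~4.

\textit{Step 2 (The sequence).} Let $\tria_0\coloneqq\{Q\}$, and let $\tria_n$ arise from $\mathcal P$ by replacing each $Q_i$ with $b_i+\sigma\tria_{n-1}$. The facets of $Q$ are never subdivided, so $\tria_n$ is conforming. The sequence is nested, and it is shape-regular because each simplex is a scaled copy of one in $\mathcal P$.

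Set $\ell_0\coloneqq0$. Let $\ell_n\coloneqq\ell$ outside of the $Q_i$, and $\ell_n(b_i+\sigma x)\coloneqq N+\ell_{n-1}(x)$ for $x\in Q$. The function $\ell_n$ is continuous and has oscillation at most one on each $T\in\tria_n$. Hence $h(T)\coloneqq\sigma^{\min_T\ell_n/N}\eqsim\operatorname{diam}(T)$ shows that the sequence has grading $\sigma^{-1/N}$.

\textit{Step 3 (One generation).} Let $n\geq1$. Call $u\in\LL_k(\tria_n)$ \emph{minimal} if it has the least $L^2$-norm among all functions in $\LL_k(\tria_n)$ with the same trace on $\partial Q$. Set $D\coloneqq\bigcup\K\cup\bigcup_i\widehat Q_i$, and let $D'\subset D$ be the union of $\K$ and the caps. Let $w$ be the finite element function on $D$ of least $L^2(D)$-norm with $w(0)=1$. We claim that every minimal $u$ satisfies
\begin{equation}\label{eq:onestep}
\norm w_{L^\infty(D')}\leq C_0,\qquad\norm{u-u(0)w}_{L^\infty(D')}\leq C_0\sqrt\varepsilon\,\norm u_{L^\infty(\partial Q)}
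\end{equation}
with $C_0$ independent of $n$ and $\varepsilon$.

The simplices in $D'$ depend neither on $n$ nor on $\varepsilon$. Thus the first bound follows from $\norm w^2_{L^2(D)}\leq|D|$ and an inverse estimate. For the second one let $\tilde u\in\LL_k(\tria_n)$ agree with $u(0)w$ on $D$ and with $u$ on $\partial Q$, and vanish at all other Lagrange nodes. Outside of $D$ it is bounded by $C\norm u_{L^\infty(\partial Q)}$ and supported in a set of volume at most $\varepsilon$. The function $u-u(0)w$ vanishes at $0$, so it is orthogonal to $w$ in $L^2(D)$. Therefore
\[
\norm{u-u(0)w}^2_{L^2(D)}=\norm u^2_{L^2(D)}-\norm{\tilde u}^2_{L^2(D)}\leq\norm{\tilde u}^2_{L^2(Q\setminus D)}\leq C\varepsilon\norm u^2_{L^\infty(\partial Q)},
\]
and the inverse estimate proves~\eqref{eq:onestep}.

Minimizing over $\widehat Q_i$ for given $w(b_i)$ contributes $z\,w(b_i)^2$ to $\norm w^2_{L^2(D)}$, with the same $z$ for all $i$. Comparison with a constant shows that $z\leq2|Q_1|$. Hence $|w(b_i)|\geq2\tau$ by (S3). In particular, $2\tau\leq C_0$.

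\textit{Step 4 (Iteration).} Set $A\coloneqq2C_0/\tau\geq4$ and choose $\varepsilon$ with $C_0A\sqrt\varepsilon\leq\tau$. Let $u$ be minimal with $\norm u_{L^\infty(\partial Q)}\leq A|u(0)|$. Since $\partial Q_i\subset D'$, we conclude from~\eqref{eq:onestep} that
\[
|u(b_i)|\geq\tau|u(0)|\qquad\text{and}\qquad\norm u_{L^\infty(\partial Q_i)}\leq2C_0|u(0)|\leq A|u(b_i)| .
\]
The function $u(b_i+\sigma\,\cdot)$ is minimal in $\LL_k(\tria_{n-1})$, so the argument can be repeated. Thus the minimal function $u_n\in\LL_k(\tria_n)$ with trace one satisfies $|u_n|\geq\tau^n$ at the $r^n$ interior vertices $b_{i_1}+\sigma b_{i_2}+\dots+\sigma^{n-1}b_{i_n}$. Their patches have diameter $\eqsim\sigma^n$. On each of them $u_n$ has a zero, because it is orthogonal to the hat function. Inverse estimates give
\begin{equation}\label{eq:growth}
\norm{u_n}_p\gtrsim\big(\tau(r\sigma^d)^{1/p}\big)^n\qquad\text{and}\qquad\norm{\nabla u_n}_1\gtrsim(\tau r\sigma^{d-1})^n .
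\end{equation}

\textit{Step 5 (Smooth data).} Let $x$ range over the Lagrange nodes on $\partial Q$. These nodes and their basis functions $\Phi_x$ are the same for all $n\geq1$. Choose a smooth $f_x$, compactly supported in the interior of a simplex of $\mathcal P$ containing $x$, with $(f_x,v)=v(x)$ for all $v\in\PP_k$. By minimality, $(u_n,v)=\sum_xv(x)(u_n,\Phi_x)$ for all $v\in\LL_k(\tria_n)$. This means that
\[
u_n=\sum_x(u_n,\Phi_x)\,\Pi_nf_x .
\]
The coefficients are bounded since $\norm{u_n}_2^2\leq|Q|$. By~\eqref{eq:growth}, one of the finitely many $f_x$ has the asserted property.
\end{proof}

The following lemma is our tool for checking (S3).

\begin{lemma}[Loaded gain]\label{lem:load}
Let $\K$ have gain $g$ from $a$ to $b\neq a$, let $b\in T\in\K$, and let $z\geq0$. The minimizer of $\norm w_2^2+z\,w(b)^2$ subject to $w(a)=1$ satisfies
\[
|w(b)|\geq\frac{|g|}{1+C(d,k)\,z/|T|}.
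\]
\end{lemma}
\begin{proof}
Let $w_0$ be the minimizer for $z=0$, and let $R$ represent the evaluation at $b$ on $\{v\in\LL_k(\K)\colon v(a)=0\}$. Then $w=w_0-z\,w(b)R$, and $0\leq R(b)\leq G_k(b,b)\leq C(d,k)/|T|$.
\end{proof}

\section{Complexes with large gain}\label{sec:gain}
We construct the complexes for the Lebesgue norms in Sections~\ref{sec:tree}--\ref{sec:cones} and the one for the Sobolev norms in Section~\ref{sec:chain}. We call $(\K,a,b)$ \emph{upright} if there is a linear function, the \emph{height}, for which the vertex $a$ is the unique lowest point and the vertex $b$ is a highest point of $\bigcup\K$. In this case we move $a$ to $0$. We take a simplex $Q$ with vertex $0$ and horizontal opposite facet that contains $\bigcup\K\setminus\{0\}$ in its interior. Then (S1) holds with $r=1$, $b_1=b$, and all small $\sigma$.

\subsection{Linear elements in three dimensions}\label{sec:tree}
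\begin{lemma}[Ternary tree]\label{lem:tree}
Let $d=3$, $k=1$, $1<\lambda<3/2$, $\theta\coloneqq\theta(\lambda)$, and $N\geq1$. There is an upright $(\K,0,b)$ in $\{|x_1|,|x_2|\leq x_3\leq2\}$, with height $x_3$, whose gain has modulus at least $\lambda^N/8$. The edge distance from $0$ to $b$ exceeds $N$, and $b$ lies in a tetrahedron of volume $\theta^N/9$.
\end{lemma}
\begin{proof}
Note that $\theta<\frac19$. Let $\epsilon_i\coloneqq1$ for $i\equiv1\bmod3$ and $\epsilon_i\coloneqq0$ otherwise. We set
\[
P_{j,i}\coloneqq\big(3^{j-N}i,\ \epsilon_i,\ 1+\theta+\dots+\theta^j\big)\qquad\text{for }0\leq j\leq N\text{ and }0\leq i<3^{N-j}.
\]
For fixed $j<N$ the triangles $\Delta_{j,i}\coloneqq[P_{j,3i},P_{j,3i+1},P_{j,3i+2}]$ are disjoint and have total area $\frac13$. Layer $0$ of $\K$ consists of the tetrahedra $0*\Delta_{0,i}$. Layer $j\in\{1,\dots,N\}$ consists of the tetrahedra $\Delta_{j-1,i}*P_{j,i}$, whose $x_1$-ranges are disjoint. The tetrahedra in layer $j$ have equal volumes, with sum $\theta^j/9$. We set $b\coloneqq P_{N,0}$.

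The $L^2$-norm is invariant under the symmetries of the ternary tree. Hence the function of least norm with $w(0)=1$ has a common value $w_j$ at all $P_{j,i}$. By~\eqref{eq:mass} these values minimize
\[
2+6w_0+12w_0^2+\sum_{j=1}^N\theta^j\big(12w_{j-1}^2+6w_{j-1}w_j+2w_j^2\big).
\]
Solving the optimality conditions backwards gives $w_j=-r_jw_{j-1}$ with
\[
r_N=\frac32,\qquad r_j=\frac3{2+3\theta(4-r_{j+1})},\qquad w_0=\frac{-1}{4+\theta(4-r_1)} .
\]
The map $r_{j+1}\mapsto r_j$ is increasing on $[\lambda,\frac32]$ and bounded there by $\frac32$. By~\eqref{eq:theta} it has the fixed point $\lambda$. Thus $r_j\geq\lambda$ for all $j$, and $|w_0|\geq\frac18$.
\end{proof}

\subsection{Quadratic elements in the plane}
As in~\cite{Osw08}, we use areas of very different sizes to decouple the equations.

\begin{lemma}[Binary tree]\label{lem:binary}
For $d=k=2$ there are connected upright complexes with arbitrarily large gain.
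\end{lemma}
\begin{proof}
\textit{Step 1 (Construction).} Fix $N\geq2$ and a small $\varepsilon>0$. We start with the edge $[0,1]\times\{0\}$ of depth $0$. To each edge of depth $j<N$ we attach a triangle whose third vertex lies vertically below the midpoint of the edge, at distance $\varepsilon^{N-j}$. This triangle and its new vertex have depth $j$, and its two new edges have depth $j+1$. The resulting vertices $P$ have the abscissas $2^{-N}i$ with $0\leq i\leq2^N$.

Let $a\coloneqq(\frac12,-1)$, $P'\coloneqq(a+P)/2$, and $P''\coloneqq P'+(2^{-N-2},0)$. If $P$ has even depth, we add the \emph{outer} triangle $[a,P,P'']$. For all other $P$, including $(0,0)$ and $(1,0)$, we add the outer triangle $[P',P,P'']$. For small $\varepsilon$ the outer triangles meet each other at most in $a$, and they meet the previous triangles only in $P$. Finally we add the triangle $[(0,0),(1,0),b]$ with $b\coloneqq(\frac12,\varepsilon^{N+1})$. The resulting complex is connected and upright.

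\textit{Step 2 (The limit $\varepsilon\to0$).} The outer triangles, the triangles of depth $N-1,\dots,0$, and the last triangle form groups with areas of order $1,\varepsilon,\dots,\varepsilon^{N+1}$. Let $w$ have least norm subject to $w(a)=1$. Given its values on the preceding groups, $w$ minimizes the rescaled squared norm on the next group plus a quadratic form of size $O(\varepsilon)$, which results from eliminating all later unknowns. By induction, the nodal values of $w$ converge to those obtained by minimizing on one group after the other. We compute these limits.

By Lemma~\ref{lem:cone}, the outer triangles give $w(P)=\frac16$ if $P$ has even depth, and $w(P)=0$ otherwise. On a triangle let $u_i$ be the vertex values and $y_i$ the values at the opposite edge midpoints. The mass matrix of quadratic elements shows that minimizing with respect to $y_3$, or with respect to $u_3$, leads to
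\[
32y_3+16(y_1+y_2)-4u_3=0,\qquad\text{or}\qquad6u_3-u_1-u_2-4y_3=0 .
\]
Let $\bar y_j$ be the arithmetic mean of the midpoint values on the edges of depth $j$. The triangles of depth $N-1$ determine $\bar y_{N-1}$, which is bounded independently of $N$. For $j\leq N-2$ the first equation gives $\bar y_j=-\bar y_{j+1}+\frac1{48}$ if $j$ is even, and $\bar y_j=-\bar y_{j+1}$ if $j$ is odd. Hence $\bar y_0=N/96+O(1)$. The second equation gives $w(b)=\frac23\bar y_0=N/144+O(1)$.
\end{proof}

\subsection{Higher dimensions and degrees}\label{sec:cones}
\begin{lemma}[Cones with large gain]\label{lem:large}
For all $d\geq3$ and $k\geq1$ there are upright complexes whose gain has arbitrarily large modulus.
\end{lemma}
\begin{proof}
The cone over an upright $(\K,a,b)$ with apex $((a+b)/2,1)$ is upright. By Lemma~\ref{lem:cone}, a repeated cone over $\K$ has the gain
\begin{equation}\label{eq:conegain}
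\frac{\sum_{j=0}^kc_jG_j^\K(a,b)}{\sum_{j=0}^kc_jG^\K_j(a,a)},
\end{equation}
where the numbers $c_j>0$ depend only on $k$ and on the dimensions.

\textit{Case 1 ($k=1$).} Take $\K$ from Lemma~\ref{lem:tree}. The kernel $G_0$ is a positive constant not exceeding $G_1(a,a)$. Thus~\eqref{eq:conegain} is unbounded as $N\to\infty$.

\textit{Case 2 ($k\geq2$).} Take the planar complex $\K$ from Lemma~\ref{lem:binary} with gain $g$. By~\eqref{eq:diag} the denominator in~\eqref{eq:conegain} is at most $C/|\omega_a|$, and $|G_2(a,b)|\geq|g|/|\omega_a|$. It suffices to show that $|G_j(a,b)|\leq C(j)/|\omega_a|$ for $j\neq2$.

This is clear for $j=0$. For $j=1$ the function $G_1(a,\cdot)$ satisfies~\eqref{eq:linear} with right-hand side zero at all vertices $v\neq a$. If its modulus is maximal at such a vertex, it is maximal at all neighbors. As $\K$ is connected, we get $|G_1(a,b)|\leq G_1(a,a)$. For $j\geq3$ we have $G_j(a,\cdot)=\Pi f$, where $f$ is the area-weighted mean of the kernels $G_j^{\{T\}}(a,\cdot)$ of the single triangles $T\ni a$, extended by zero. Since $\norm f_\infty\leq C(j)/|\omega_a|$, Proposition~\ref{pro:planar} gives the bound.
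\end{proof}

\subsection{Slow decay without loss of volume}\label{sec:chain}
For Sobolev norms no amplification is needed. It suffices that the function decays more slowly than the mesh size while the small copies retain most of the volume on an exponential scale.

\begin{lemma}[Chain and distributor]\label{lem:chain}
Let $d\geq2$, $k\geq1$, and $Q\coloneqq\{x\in[0,\infty)^d\colon\sum_ix_i\leq1\}$. For all integers $N,M\geq2$ there is a complex satisfying \textup{(S1)--(S3)} with
\[
r=(M-1)^d,\qquad\sigma\eqsim(NM)^{-1},\qquad\tau\eqsim\gamma_+^{-N},
\]
where the hidden constants depend only on $d$ and $k$.
\end{lemma}
\begin{proof}
\textit{Step 1 (The chain).} Let $m$, $n$, and $c\coloneqq c_{d,k}$ be as in~\eqref{eq:constants}. Fix simplices $F\subset\R^{m-1}$ and $F'\subset\R^{n-1}$ with $m$ and $n$ vertices. Set $F_i\coloneqq\{i\}\times F\times\{0\}$ for even $i$ and $F_i\coloneqq\{i\}\times\{0\}\times F'$ for odd $i$. The simplices $T_i\coloneqq F_{i-1}*F_i$, $1\leq i\leq N$, have equal volume and form a complex. For a fixed small generic perturbation of the height $x_1$ it is upright with vertices $a\in F_0$ and $b\in F_N$. Their edge distance is at least $N$.

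\textit{Step 2 (Its gain).} We show that $|G_k(a,b)|\gtrsim\gamma_+^{-N}$. Call a function \emph{radial} if it depends only on $x_1$. Averaging over the cross sections $\{x_1=\text{const}\}$ is the orthogonal projection onto the radial finite element functions. In particular, the means over $F_0$ and over $F_N$ have radial representers.

Let $R\in\PP_k(T_1)$ represent the difference between the value at $a$ and the mean over $F_0$. This functional vanishes on the range of the averaging over $y\in F_0$, so that averaging maps $R$ to zero. Since the averaging preserves traces on $F_1$, we have $R|_{F_1}=0$. Thus $R$, extended by zero, represents the functional on the whole chain and is orthogonal to all radial functions. The same holds at $b$ with a function supported in $T_N$. Consequently, $G_k(a,b)$ equals the reproducing kernel of the radial functions at $(0,N)$.

Let $H$ be the reproducing kernel of $\PP_k$ for the weight $\mu=(1-t)^{m-1}t^{n-1}$. Then $H(0,\cdot)$ and $H(1,\cdot)$ are orthogonal polynomials of degree $k$ for the weights $t\mu$ and $(1-t)\mu$. By~\eqref{eq:jacobi},
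\[
\frac{H(0,1)^2}{H(0,0)H(1,1)}=\frac{\binom{k+m-1}k}{\binom{k+n}k}\cdot\frac{\binom{k+n-1}k}{\binom{k+m}k}=c^2 .
\]
The least squared norm of a polynomial with given end values is the quadratic form of the inverse of $(H(i,j))_{i,j\in\{0,1\}}$. We rescale the value on $F_i$ by a constant depending on the parity of $i$. Then the least squared norm of a radial function with given values on $F_0,\dots,F_N$ is the quadratic form of a tridiagonal matrix $S$ with diagonal $(1,2,\dots,2,1)$ and off-diagonal entries $\pm c$. The map $x\mapsto2-c^2/x$ is increasing and has the fixed point $1+\sqrt{1-c^2}$, so this number bounds all pivots of $S$. Hence
\[
|G_k(a,b)|\eqsim|(S^{-1})_{0N}|=\frac{c^N}{\det S}\geq\gamma_+^{-N}.
\]
By~\eqref{eq:diag} the gain from $a$ to $b$ has modulus $\gtrsim\gamma_+^{-N}$.

\textit{Step 3 (Position).} All points $x$ of the chain satisfy $|x-a|\lesssim\operatorname{height}(x-a)\lesssim N$. Hence an affine map independent of $N$ sends $a$ to $0$, the height to $\sum_ix_i$, and the rest of the chain into $(0,\infty)^d$. We then scale by a small factor $\zeta\eqsim1/N$. The cube $B\coloneqq b+[0,\zeta]^d$ meets the chain only in $b$, both lie in $\Omega\cup\{0\}$, and $|B|\eqsim|T_N|$.

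\textit{Step 4 (The distributor).} We describe a splitting of $[0,1]^d$ in direction $j$. Fix some $l\neq j$. For $1\leq i<M$ let $P_i$ have $j$-th coordinate $i/M$ and all other coordinates $\frac12$. Let $S_i$ be the simplex with vertices
\[
0,\qquad P_i,\qquad P_i-\tfrac1{3M}e_j,\qquad P_i-\tfrac14e_{j'}\quad(j'\neq j,l).
\]
Let $B_i$ be the box with lowest corner $P_i$, side length $\frac1{3M}$ in direction $j$, and side length $\frac14$ in the other directions. The $S_i$ meet each other only in $0$. The $B_i$ are disjoint, and $B_i$ meets the simplices only in $P_i$. Apart from $0$, all these sets lie in the open cube, and $|B_i|\eqsim|S_i|$.

We transfer this splitting to other boxes by scaling the axes. We split $B$ in direction $1$, all resulting boxes in direction $2$, and so on. After $d$ stages we have $r=(M-1)^d$ cubes $b_i+[0,\sigma]^d$ with $\sigma\coloneqq4^{1-d}\zeta/(3M)$. Let $\K$ consist of the chain and the simplices of all stages. Then (S1) and (S2) hold.

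Let $w$ be as in (S3), and let $P$ be the lowest corner of a box $B'$ of any stage, including $B$. The part of $\K$ in $B'$ is attached to the rest only at $P$. Minimizing over this part, together with its terms $z\,w(b_i)^2$, leaves a term $z'w(P)^2$. Comparison with a constant shows that $z'\leq3|B'|$. This is at most a multiple of the volume of the simplex leading to $P$. Lemma~\ref{lem:load} and Step~2 therefore give $|w(b)|\gtrsim\gamma_+^{-N}$. By Lemmas~\ref{lem:load} and~\ref{lem:cone}, each of the $d$ simplices between $b$ and $b_i$ reduces $|w|$ by at most a constant factor. This proves (S3).
\end{proof}

\section{Summary: Proofs of the main results}\label{sec:summary}
We now combine the stability estimates of Sections~\ref{sec:planar} and~\ref{sec:graded} with the constructions of Sections~\ref{sec:substitution} and~\ref{sec:gain}. Since $\Pi$ is self-adjoint, $L^\infty$-stability implies $L^p$-stability for all $p$ by duality and interpolation.

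\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) follows from Proposition~\ref{pro:planar}. In the cases of (b), Lemmas~\ref{lem:binary} and~\ref{lem:large} provide an upright complex whose gain has modulus greater than two. For small $\sigma$, Lemma~\ref{lem:load} gives (S3) with some $\tau>1$. We apply Proposition~\ref{pro:subst}(a) with $r=N=1$ and $p=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Part (a) is Proposition~\ref{pro:stability}, because $\kappa=1+2d/k$ gives $c=d/(k+d)$. For (b) choose $\gamma_1\in(\gamma_+,\gamma)$ and use Lemma~\ref{lem:chain} with $M\coloneqq\lceil\gamma_1^N\rceil$. As $N\to\infty$,
\[
\sigma^{-1/N}\to\gamma_1<\gamma\qquad\text{and}\qquad\tau r\sigma^{d-1}\gtrsim N^{1-d}(\gamma_1/\gamma_+)^N\to\infty .
\]
We fix a large $N$ and apply Proposition~\ref{pro:subst}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
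Proposition~\ref{pro:3d} contains the stability statements. For the counterexamples we use Lemma~\ref{lem:tree}. The simplex $Q$ can be chosen independently of $N$, and (S1) holds for $\sigma\coloneqq\theta^{N/3}$ and large $N$. Lemma~\ref{lem:load} gives (S3) with $\tau\eqsim\lambda^N$. The resulting sequence has grading $\theta(\lambda)^{-1/3}$, and
\[
\tau\sigma^{3/p}\eqsim\big(\lambda\,\theta(\lambda)^{1/p}\big)^N .
\]
For $p>p^*$ the base exceeds one for some $\lambda$, by~\eqref{eq:theta}. For $p=\infty$ it exceeds one for every $\lambda>1$, and $\theta(\lambda)^{-1/3}\to9^{1/3}$ as $\lambda\to1$. In both cases Proposition~\ref{pro:subst}(a) applies for large $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bisection}]
We have $\gamma=2$. For (a), Theorem~\ref{thm:sobolev} requires $2^{d/2}<\gamma_-$. This holds for $d=2$ and all $k$. It also holds for $d=3$ and $k\geq2$, where $\gamma_-\geq\Gamma(\frac35)=3$. The case $d=3$, $k=1$ follows from Theorem~\ref{thm:3d}(b).

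For (b) we need $2^{1+d/2}<\gamma_-$. This holds for $k\geq d\,2^{d/2}$. It holds for $d=3$ and $k\geq6$ since $\Gamma(\frac13)=3+2\sqrt2>4\sqrt2$, and for $d=2$ and $k\geq3$ since $\Gamma(\frac25)>4$. For $d=k=2$ we use Proposition~\ref{pro:stability} with $\kappa=\frac52$, for which $\Gamma(c)=\Gamma(\frac37)>4$.
\end{proof}

\begin{remark}[Zero boundary values]
All results also hold for the projection onto $\LL_k(\tria)\cap H^1_0(\Omega)$, with $f$ having zero trace if $s=1$. The test functions in Sections~\ref{sec:planar} and~\ref{sec:graded} preserve zero traces. In Step~5 of the proof of Proposition~\ref{pro:subst}, set $\Phi\coloneqq\sum_x\Phi_x$. Then $u_n-\Phi$ is the projection of $-\Phi$. We may replace $-\Phi$ by a fixed function in $C_c^\infty(\Omega)$ that is supported in the same simplices and has the same moments up to degree $k$ on each of them.
\end{remark}

\begin{thebibliography}{BDSW21}\small
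\bibitem[AB14]{AB14} K.~A. Adiprasito and B.~Benedetti, \emph{Linear embeddings of contractible and collapsible complexes}, arXiv:1403.5217 (2014).
\bibitem[BY14]{BY14} R.~E. Bank and H.~Yserentant, \emph{On the $H^1$-stability of the $L_2$-projection onto finite element spaces}, Numer. Math. 126 (2014).
\bibitem[Bin83]{Bin83} R.~H. Bing, \emph{The geometric topology of 3-manifolds}, Amer. Math. Soc., 1983.
\bibitem[BPS02]{BPS02} J.~H. Bramble, J.~E. Pasciak, and O.~Steinbach, \emph{On the stability of the $L^2$ projection in $H^1(\Omega)$}, Math. Comp. 71 (2002).
\bibitem[BDSW21]{BDSW21} D.~Breit, L.~Diening, J.~Storn, and J.~Wichmann, \emph{The parabolic $p$-Laplacian with fractional differentiability}, IMA J. Numer. Anal. 41 (2021).
\bibitem[Car02]{Car02} C.~Carstensen, \emph{Merging the Bramble--Pasciak--Steinbach and the Crouzeix--Thom\'ee criterion for $H^1$-stability of the $L^2$-projection onto finite element spaces}, Math. Comp. 71 (2002).
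\bibitem[Che06]{Che06} V.~S. Chelyshkov, \emph{Alternative orthogonal polynomials and quadratures}, Electron. Trans. Numer. Anal. 25 (2006).
\bibitem[Cie63]{Cie63} Z.~Ciesielski, \emph{Properties of the orthonormal Franklin system}, Studia Math. 23 (1963).
\bibitem[CT87]{CT87} M.~Crouzeix and V.~Thom\'ee, \emph{The stability in $L_p$ and $W^1_p$ of the $L_2$-projection onto finite element function spaces}, Math. Comp. 48 (1987).
\bibitem[DLT26]{DLT26} L.~Diening, V.~Lingert, and T.~Tscherpel, \emph{Sobolev stability of the $L^2$-projection on hybrid meshes}, arXiv:2607.02362 (2026).
\bibitem[DST21]{DST21} L.~Diening, J.~Storn, and T.~Tscherpel, \emph{On the Sobolev and $L^p$-stability of the $L^2$-projection}, SIAM J. Numer. Anal. 59 (2021).
\bibitem[DST23]{DST23} L.~Diening, J.~Storn, and T.~Tscherpel, \emph{Grading of triangulations generated by bisection}, arXiv:2305.05742 (2023).
\bibitem[DDW75]{DDW75} J.~Douglas, Jr., T.~Dupont, and L.~Wahlbin, \emph{The stability in $L^q$ of the $L^2$-projection into finite element function spaces}, Numer. Math. 23 (1975).
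\bibitem[Dub91]{Dub91} M.~Dubiner, \emph{Spectral methods on triangles and other domains}, J. Sci. Comput. 6 (1991).
\bibitem[EI06]{EI06} G.~Ewald and M.~Ishida, \emph{Completion of real fans and Zariski--Riemann spaces}, Tohoku Math. J. 58 (2006).
\bibitem[GHS16]{GHS16} F.~D. Gaspoz, C.-J. Heine, and K.~G. Siebert, \emph{Optimal grading of the newest vertex bisection and $H^1$-stability of the $L_2$-projection}, IMA J. Numer. Anal. 36 (2016).
\bibitem[Osw08]{Osw08} P.~Oswald, \emph{A counterexample concerning the $L_2$-projector onto linear spline spaces}, Math. Comp. 77 (2008).
\bibitem[SZ90]{SZ90} L.~R. Scott and S.~Zhang, \emph{Finite element interpolation of nonsmooth functions satisfying boundary conditions}, Math. Comp. 54 (1990).
\bibitem[Sha01]{Sha01} A.~Yu. Shadrin, \emph{The $L_\infty$-norm of the $L_2$-spline projector is bounded independently of the knot sequence: a proof of de Boor's conjecture}, Acta Math. 187 (2001).
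\bibitem[TV16]{TV16} F.~Tantardini and A.~Veeser, \emph{The $L^2$-projection and quasi-optimality of Galerkin methods for parabolic equations}, SIAM J. Numer. Anal. 54 (2016).
\end{thebibliography}

\end{document}
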